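\documentclass[11pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref,enumerate}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\trel}{t_{\textsc{rel}}}
\newcommand{\thit}{t_{\textsc{hit}}}
\newcommand{\tdis}{t_{\textsc{dis}}}
\newcommand{\dtv}{\mathrm{d}_{\textsc{tv}}}
\newcommand{\supp}{\operatorname{supp}}

\title{Cutoff and Gaussian profile for the zero-range process\\ on the complete graph and beyond}
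\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unit-rate zero-range process with density $\rho>0$ on a large regular graph with $n$ vertices. We show that it has a cutoff at time $(\rho+\frac12\rho^2)\thit$ whenever the hitting time $\thit$ of a single random walk exceeds its relaxation time by a large enough power of $\log n$, and we give a formula for the mixing time from every initial configuration. This applies to all expanders and to tori of dimension $d\ge3$. On the complete graph, we prove that the cutoff window has order $\sqrt n$ and that the limit profile is Gaussian, as conjectured by Merle and Salez (2018). The same profile, with an explicit variance, holds on expanders, hypercubes and tori of dimension $d\ge5$. The proof uses an exact solution of a Poisson equation, a smoothed maximum principle, and an energy estimate for a tagged particle.
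\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and results}

In the unit-rate \emph{zero-range process} of Spitzer \cite{Spitzer}, $m$ particles share $n$ sites, and every occupied site releases one particle at rate $1$. The destination is drawn from an irreducible symmetric stochastic matrix $P$ on $[n]=\{1,\ldots,n\}$. Writing $|\eta|=\sum_x\eta_x$, the state space is $\Omega:=\{\eta\in\dZ_+^n\colon|\eta|=m\}$ and the generator is
\[
(\cL f)(\eta):=\sum_{x,y\in[n]}\one_{(\eta_x>0)}P(x,y)\left(f(\eta+\delta^y-\delta^x)-f(\eta)\right),
\]
where $(\delta^x)_{x\in[n]}$ is the canonical basis of $\dR^n$. The equilibrium is the uniform law $\pi$ on $\Omega$. We set
\[
\dtv(\eta;t):=\left\|\PP_\eta(\eta(t)\in\cdot)-\pi\right\|_{\textsc{tv}},\qquad
\tmix(\eta;\varepsilon):=\min\{t\ge0\colon\dtv(\eta;t)\le\varepsilon\},
\]
and we write $\dtv(t)$ and $\tmix(\varepsilon)$ for the maxima of these quantities over $\eta\in\Omega$.

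Merle and Salez \cite{MS} studied the \emph{mean-field} case $P\equiv\frac1n$, with $m/n\to\rho$. They proved that if the $i$th largest entry of $\eta/n$ tends to $u_i$ for each $i$, then
\begin{equation}\label{eq:MS}
\frac{\tmix(\eta;\varepsilon)}{n}\ \xrightarrow[n\to\infty]{}\ (1+\rho)u_1-\frac12\sum_{i\ge1}u_i^2 .
\end{equation}
They conjectured that the resulting cutoff has a window of order $\sqrt n$ and a Gaussian profile, and they asked for an extension to tori of dimension $d\ge2$. We prove the conjecture, and we extend (\ref{eq:MS}) to a class of geometries which contains all tori of dimension $d\ge3$.

Our results are expressed in terms of a single random walk. Let $\Delta:=I-P$, and let $\trel$ be the inverse of the smallest non-zero eigenvalue of $\Delta$. Define the \emph{Green function} and the \emph{hitting time} by
\[
Z(x,y):=\int_0^\infty\left(e^{-t\Delta}(x,y)-\frac1n\right)dt,\qquad z:=\max_xZ(x,x),\qquad\thit:=nz .
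\]
The name comes from the fact that $nZ(x,x)$ is the mean time needed by the walk to hit $x$ from a uniform starting point \cite[Chapter 2]{AF}. Throughout the paper, $m$ and $P$ depend on $n\to\infty$, and
\begin{equation}\label{assume}
\frac mn\to\rho\in(0,\infty),\qquad\max_xP(x,x)\le\frac12,\qquad\trel\le n^3 .
\end{equation}
The last two conditions hold in the mean-field case, and for simple random walk on any connected regular graph. To $\eta\in\Omega$ we attach its \emph{potential} $h=h(\eta):=Z\eta$, the maximum $H(\eta):=\max_xh_x(\eta)$, and the \emph{dissolution time}
\begin{equation}\label{def:tdis}
\tdis(\eta):=\left(1+\frac mn\right)H(\eta)-\frac1{2n}\langle\eta,Z\eta\rangle ,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the standard inner product on $\dR^n$.

\begin{theorem}[Mixing times]\label{th:main}
Assume (\ref{assume}) and $\trel\log^{12}n\le\thit$. Then, for each fixed $\varepsilon\in(0,1)$,
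\[
\max_{\eta\in\Omega}\left|\tmix(\eta;\varepsilon)-\tdis(\eta)\right|=\cO\left(\sqrt{\trel\,\thit}\,\log^6n\right).
\]
\end{theorem}

In the mean-field case, $\trel=1$ and $Z(x,y)=\one_{(x=y)}-\frac1n$. The theorem then reads
\[
\tmix(\eta;\varepsilon)=\left(1+\frac mn\right)\max_x\eta_x-\frac1{2n}\sum_x\eta_x^2+\cO\left(\sqrt n\log^6n\right),
\]
which is (\ref{eq:MS}) with an error term. In general, we will see that the maximum of $\tdis$ over $\Omega$ is
\[
t_\star:=z\left(m+\frac{m^2}{2n}\right).
\]

\begin{corollary}[Cutoff]\label{co:cutoff}
Assume (\ref{assume}) and $\trel\log^{12}n=o(\thit)$. Then, for each fixed $\varepsilon\in(0,1)$,
\[
\frac{\tmix(\varepsilon)}{\thit}\ \xrightarrow[n\to\infty]{}\ \rho+\frac12\rho^2 .
\]
\end{corollary}

For example, on the discrete torus with $n$ vertices and fixed dimension $d\ge3$, we have $\trel=\Theta(n^{2/d})$, and $z$ tends to the mean number $g_d$ of visits of simple random walk on $\dZ^d$ to its starting point (time $0$ included). Cutoff thus occurs at time $g_d(\rho+\frac12\rho^2)n$.

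Our second theorem describes the transition itself. Let $\Phi$ be the standard normal distribution function, and set
\[
\fv(\rho):=\int_0^\rho(1+r)^2(1+2r)\,dr=\rho+2\rho^2+\frac53\rho^3+\frac12\rho^4,\qquad\fw:=z\sqrt{n\,\fv(\rho)} .
\]

\begin{theorem}[Gaussian profile]\label{th:profile}
Assume (\ref{assume}) and
\begin{equation}\label{assume:profile}
\thit=\cO(n),\qquad\trel\log^{12}n=o(\sqrt n).
\end{equation}
Then, for each fixed $\lambda\in\dR$,
\[
\dtv(t_\star+\lambda\fw)\ \xrightarrow[n\to\infty]{}\ 1-\Phi(\lambda).
\]
\end{theorem}

Condition (\ref{assume:profile}) holds on the complete graph, on all regular expanders (since $z\le\trel$), on hypercubes, and on tori of dimension $d\ge5$. In the mean-field case we obtain
\[
\tmix(\varepsilon)=m+\frac{m^2}{2n}+\Phi^{-1}(1-\varepsilon)\sqrt{n\,\fv(\rho)}+o(\sqrt n),
\]
which settles the conjecture of \cite{MS}. The powers of $\log n$ have not been optimized. Our results do not cover cutoff on the two-dimensional torus, nor the profile in dimensions $3$ and $4$.

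\subsection{The condensate heuristic}

The constants can be guessed from the solid-liquid picture of \cite{MS}. Place all particles on a site $x$ with $Z(x,x)=z$, and suppose that $rn$ of them have already spread out and reached a local equilibrium. A distant site is then occupied with probability $\frac r{1+r}$. A particle leaving $x$ escapes to the bulk with probability about $1/z$. The mass of the bulk should therefore behave like a birth-and-death chain with upward rate $\frac1z$ and downward rate $\frac r{z(1+r)}$. The time this chain needs to reach $m$ has mean about $zn\int_0^\rho(1+r)dr$ and variance about $z^2n\fv(\rho)$.

We will not prove local equilibrium. Instead, we use an exact identity: for each site $x$ there is an explicit quadratic polynomial $V_x$ on $\Omega$ such that
\[
\cL V_x=-1\qquad\text{on }\{\eta_x>0\}.
\]
Thus $V_x$ counts down the time left before $x$ is emptied, and $\tdis$ is essentially $\max_xV_x$. The lower bounds follow quickly from this identity, and the Gaussian profile comes from the associated martingale. The upper bounds are harder. Outside the mean-field case, a site which has been emptied can be refilled by its neighbours, and a high site need not drift downwards.

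\subsection{Proof outline}

From now on, $L:=\log n$, and $n$ is assumed to be large. Constants, explicit or implicit, depend only on $\rho$, except in Section \ref{sec:profile} where they may also depend on $\sup_nz$.

In Section \ref{sec:liquid}, we construct a set of \emph{liquid} configurations from which the process mixes in time $\cO(L^7\trel)$, and we show that this set withstands a slow injection of particles. In Section \ref{sec:fast}, we feed the particles of an arbitrary configuration into the liquid at that slow rate. The time this takes is controlled by the potential.

\begin{proposition}[Fast mixing]\label{pr:fast}
Under (\ref{assume}), there is a constant $C$ such that for all $\eta\in\Omega$,
\[
\dtv\left(\eta;\,C(L^4H(\eta)+L^{12}\trel)\right)\le\frac Cn .
\]
\end{proposition}

Since $\dtv(\eta;\cdot)$ is non-increasing, the strong Markov property then gives, for all $t,\ell\ge0$,
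\begin{equation}\label{eq:reduction}
\dtv\left(\eta;\,t+C(L^4\ell+L^{12}\trel)\right)\le\PP_\eta\left(\min_{s\le t}H(\eta(s))>\ell\right)+\frac Cn .
\end{equation}
It remains to find when $H$ becomes small. This is done in Section \ref{sec:solid}, with a precision that depends on the \emph{solid mass}
\[
\fs(\eta):=\sum_x(\eta_x-L^2)_+ .
\]

\begin{proposition}[Dissolution]\label{pr:dissolution}
Assume (\ref{assume}). Let $k=k(n)$ satisfy $L^6\trel/z\le k\le m$, and set $\ell:=L\sqrt{zk\,\trel}$. Uniformly over all $\eta\in\Omega$ with $H(\eta)\le zk$,
\[
\PP_\eta\Big(H(\eta(t))>\ell\text{ and }\fs(\eta(t))\le k\text{ for all }t\le\tdis(\eta)+L\ell\Big)\ \xrightarrow[n\to\infty]{}\ 0 .
\]
\end{proposition}

The choice $k=m$ yields the upper bound in Theorem \ref{th:main}. That theorem reduces Theorem \ref{th:profile} to initial states in which one site carries almost all the mass. In Section \ref{sec:profile}, we follow such a condensate until it has nearly vanished, and then apply Proposition \ref{pr:dissolution} with a much smaller $k$.

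\begin{proposition}[Single condensate]\label{pr:single}
Assume (\ref{assume}) and (\ref{assume:profile}). Suppose that $Z(1,1)=z-o(1)$, and that $\eta\in\Omega$ satisfies $k:=m-\eta_1=o(n)$. Then, for each fixed $\lambda\in\dR$,
\begin{align*}
\liminf_{n\to\infty}\ \dtv\left(\eta;\,\tdis(\eta)+\lambda\fw\right)&\ \ge\ 1-\Phi(\lambda),\\
\limsup_{n\to\infty}\ \dtv\left(\eta;\,\tdis(\eta)+\tfrac k2+\lambda\fw\right)&\ \le\ 1-\Phi(\lambda).
\end{align*}
\end{proposition}

\subsection{Related works}

The closest work is \cite{MS}, from which we take the division of the problem into a dissolution stage and a fast mixing stage. On the complete graph, cutoff was later proved for bounded monotone rates by Hermon and Salez \cite{HS}, and for unbounded monotone rates of sublinear growth by Tran \cite{Tran}. These papers allow more general rates than we do, and they determine the mixing time to first order.

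On the cycle, the process is tied to the exclusion process, whose cutoff was analysed by Lacoin \cite{Lac1,Lac2}. The mixing time is there of order $n^2\log n$, while $\trel$ and $\thit$ are both of order $n^2$. Some separation between these two scales is thus needed in Corollary \ref{co:cutoff}. For other graphs, the best estimates we know of come from the spectral gap, whose order was found by Morris \cite{Morris} on tori and by Hermon and Salez \cite{HSgap} in general. They give $\tmix=\cO(n\trel)$. This is the right order on expanders, but it is too large by a factor $n^{2/d}$ on tori of dimension $d\ge3$. For the exclusion process, cutoff on tori of every dimension was recently obtained in \cite{Chen,HKS}. It occurs on the scale $\trel\log n$, by a different mechanism.

Several of our tools have earlier sources. Path coupling \cite{BD} through a tagged particle was used for the mean-field model in \cite{HS}. There, two tagged particles can meet in a single jump, and we replace that step by an energy estimate. Our process is a closed Jackson network \cite{Jackson}, and Lemma \ref{lm:domination} is in the spirit of Massey's operator bounds on the transient law of such networks \cite{Massey}. Quadratic test functions are a standard source of identities in queueing theory \cite{BPT,KK}. The regularized maximum of Section \ref{sec:smooth} is a classical device in convex optimization \cite{Nesterov}.

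\section{Stability of the liquid phase}\label{sec:liquid}

We use the usual graphical construction. For $x\ne y$, \emph{arrows} from $x$ to $y$ occur at the times of independent Poisson processes of rate $P(x,y)$. Each arrow moves one particle, unless $x$ is empty. Independently, \emph{marks} occur on each site at a rate $\alpha$ specified in (\ref{def:scales}) below. The zero-range process ignores the marks, while the \emph{process with immigration} receives a new particle at each mark. Both are defined on all of $\dZ_+^n$ and preserve the coordinatewise order. From a common initial state, the first stays below the second.

Let $S_x(t)$ be the number of arrows into $x$ minus the number of arrows out of $x$, up to time $t$. This is a symmetric random walk, jumping in each direction at rate $1-P(x,x)\in[\frac12,1]$. Every outgoing arrow is used as long as $x$ is occupied. Hence, if no particle immigrates at $x$ during $[s,t]$, either process $\xi(\cdot)$ satisfies
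\begin{equation}\label{eq:reflection}
\xi_x(t)\le\big(\xi_x(s)+S_x(t)-S_x(s)\big)\vee\max_{u\in[s,t]}\big(S_x(t)-S_x(u)\big).
\end{equation}

\subsection{Geometric domination}

For a vector $\phi$ with entries in $(0,1)$, let $\nu_\phi$ be the product law with $\nu_\phi(\xi_x\ge j)=\phi_x^j$ for all $j\in\dZ_+$. A number stands for the corresponding constant vector, and $\preceq$ denotes stochastic domination.

\begin{lemma}[Comparison principle]\label{lm:domination}
Let $\Lambda\subseteq[n]$ and $\beta\in\dR_+^\Lambda$. Consider the process on $\dZ_+^\Lambda$ in which particles are created at $x$ at rate $\beta_x$, and each occupied site $x$ sends a particle to $y\in[n]$ at rate $P(x,y)$, the particle being deleted if $y\notin\Lambda$. Let $\phi(t):=1-e^{-\gamma t}\psi$ with $\psi\in(0,1)^\Lambda$ and $\gamma\ge0$, and suppose that
\[
\beta_x+\sum_{y\in\Lambda}P(x,y)\phi_y(t)-\phi_x(t)\le\gamma\qquad(x\in\Lambda,\ t\ge0).
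\]
If the initial law is dominated by $\nu_{\phi(0)}$, then the law at time $t$ is dominated by $\nu_{\phi(t)}$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the generator, which is a bounded operator, and write $D_xf(\xi):=f(\xi+\delta^x)-f(\xi)$. For bounded $f$, the identity $\nu_\phi[\one_{(\xi_x>0)}f(\xi-\delta^x)]=\phi_x\nu_\phi[f]$ and the symmetry of $P$ give
\[
\nu_\phi[\mathcal Af]=\sum_{x\in\Lambda}\Big(\beta_x+\sum_{y\in\Lambda}P(x,y)\phi_y-\phi_x\Big)\nu_\phi[D_xf].
\]
On a single site, $\nu_\phi[f]=f(0)+\sum_{j\ge0}\phi^{j+1}(f(j+1)-f(j))$. Differentiating this yields
\[
(1-\phi_x)\,\partial_{\phi_x}\nu_\phi[f]=\nu_\phi[(\xi_x+1)D_xf].
\]
Now let $f$ be bounded and increasing. By monotonicity of the dynamics, so is $f_s:=e^{(t-s)\mathcal A}f$. Since $\phi_x'=\gamma(1-\phi_x)$, we obtain
\[
\frac d{ds}\nu_{\phi(s)}[f_s]\ \ge\ \gamma\sum_{x\in\Lambda}\nu_{\phi(s)}[\xi_xD_xf_s]\ \ge\ 0 .
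\]
Hence $\nu_{\phi(0)}[f_0]\le\nu_{\phi(t)}[f]$. As $f_0$ is increasing, the claim follows.
\end{proof}

We fix three constants $p<p_1<q$ in $(0,1)$:
\[
p:=\frac{2\rho}{1+2\rho},\qquad p_1:=1-\frac{1-p}e,\qquad q:=p_1(2-p_1).
\]
The coordinatewise maximum of two independent samples of $\nu_{p_1}$ is dominated by $\nu_q$, because $2-p_1^j\le(2-p_1)^j$ for all $j\in\dZ_+$.

Let $\pi_k$ be the uniform law on configurations with $k$ particles, that is, $\nu_p$ conditioned on $|\xi|=k$. Adding a particle at $x$ with probability $(\xi_x+1)/(k+n)$ turns $\pi_k$ into $\pi_{k+1}$, so $\pi_k\preceq\pi_{k+1}$. Moreover $\nu_p(|\xi|\ge m)\ge\frac12$, since $\nu_p$ has density $2\rho$. Therefore
\begin{equation}\label{eq:ensembles}
\pi_k[f]\le2\nu_p[f]\qquad\text{for all }k\le m\text{ and all increasing }f\ge0 .
\end{equation}

\subsection{Porosity}

Given a constant $C_0$, define
\begin{equation}\label{def:scales}
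K:=\lceil C_0L\rceil,\qquad\tau:=K(K^2+1),\qquad N:=\lceil60\,\tau\trel L\rceil,\qquad T:=N\tau,\qquad\alpha:=\frac1T .
\end{equation}
Thus $\tau=\Theta(L^3)$ and $T=\Theta(L^7\trel)$. The intervals $[(j-1)\tau,j\tau]$, $j\ge1$, are called \emph{slots}. A slot is \emph{porous} for a trajectory if every site is empty for a total time of at least $1$ during that slot. For $\xi\in\dZ_+^n$, let $b(\xi)$ be the probability that one of the first $N$ slots fails to be porous for the process with immigration started from $\xi$. The function $b$ is increasing.

\begin{lemma}[All sites are often empty]\label{lm:porous}
If $C_0$ is large enough, then $\nu_q[b]\le n^{-14}$.
\end{lemma}

\begin{proof}
Start the process with immigration from $\nu_q$. Lemma \ref{lm:domination}, with $\Lambda=[n]$, $\beta_x=\gamma=\alpha$ and $\psi=1-q$, shows that $\PP(\xi_x(s)\ge K)\le q_1^K$ for all $s\le T$, where $q_1:=1-(1-q)/e$.

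Cut each slot into $K$ blocks of length $K^2+1$. Call the block starting at time $s$ \emph{successful} for $x$ if the following three things happen: there is no mark at $x$ in the block; the walk $S_x(\cdot)-S_x(s)$ hits $-K$ during $[s,s+K^2]$; and no arrow enters $x$ in the unit of time following the first such hit. For fixed $x$, successes are independent across blocks. By the central limit theorem, each has probability at least some absolute constant $c>0$. If the block is successful and $\xi_x(s)\le K$, then (\ref{eq:reflection}) shows that $x$ is empty at the hitting time, and it remains empty for one unit of time. A union bound gives
\[
\nu_q[b]\le nT\left(q_1^K+(1-c)^K\right).
\]
Since $T\le n^4$ for large $n$, the claim follows.
\end{proof}

The constant $C_0$ is now fixed.

\subsection{Mixing of a tagged particle}

In the next lemma, $\mathcal K$ denotes the transition kernel over time $T$, either of the zero-range process or of the process with immigration.

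\begin{lemma}[Moving one particle]\label{lm:tagged}
For all $\omega\in\dZ_+^n$ and $x,y\in[n]$,
\[
\left\|\mathcal K(\omega+\delta^x,\cdot)-\mathcal K(\omega+\delta^y,\cdot)\right\|_{\textsc{tv}}\le b(\omega)+n^{-4}.
\]
\end{lemma}

\begin{proof}
Run the process from $\omega$ and set $a_i(t):=\one_{(\omega_i(t)=0)}$. Given this trajectory, let $X$ be a walk jumping from $i$ to $j$ at rate $a_i(t)P(i,j)$. Adding up the rates shows that $\omega(t)+\delta^{X(t)}$ is a copy of the process started from $\omega+\delta^{X(0)}$. The first $N$ slots are porous for $\omega(\cdot)$ with probability at least $1-b(\omega)$. It therefore suffices to fix such a trajectory and a set $B\subseteq[n]$, and to prove that
\[
u_i(t):=\PP(X(T)\in B\mid X(t)=i)
\]
satisfies $|u_x(0)-u_y(0)|\le n^{-4}$.

Put $w:=\Delta u$ and $\mathcal E:=\langle u,\Delta u\rangle$, and let $\|\cdot\|$ be the Euclidean norm. The backward equation reads $u'=aw$, the product being coordinatewise. Hence
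\[
w'=\Delta(aw),\qquad\mathcal E'=2\|aw\|^2 .
\]
Consider a slot $[s_0,s_1]$, and let $D:=\int_{s_0}^{s_1}\|aw\|^2dt$. By porosity, the minimum of $w_i^2$ over the slot is at most $\int_{s_0}^{s_1}a_iw_i^2\,dt$. Consequently, for each site $i$,
\[
|w_i(s_1)|\le\left(\int_{s_0}^{s_1}a_iw_i^2\,dt\right)^{1/2}+\int_{s_0}^{s_1}|w_i'|\,dt .
\]
The operator norm of $\Delta$ is at most $2$, so the Minkowski and Cauchy--Schwarz inequalities give
\[
\|w(s_1)\|\le\sqrt D+2\int_{s_0}^{s_1}\|aw\|\,dt\le3\sqrt{\tau D}.
\]
By the spectral theorem, $\mathcal E\le\trel\|w\|^2$. We deduce that
\[
\mathcal E(s_0)=\mathcal E(s_1)-2D\le\left(1-\frac2{9\tau\trel}\right)\mathcal E(s_1).
\]
Iterating over the $N$ slots and using $\mathcal E(T)\le n$, we get $\mathcal E(0)\le n^{-12}$. Finally, the Poincar\'e inequality gives $(u_x(0)-u_y(0))^2\le2\trel\,\mathcal E(0)\le n^{-8}$.
\end{proof}

\subsection{Liquid configurations}

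Call $\xi\in\dZ_+^n$ \emph{liquid} if $\EE[b(\xi\vee\xi')]\le n^{-5}$, where $\xi'$ has law $\nu_p$. A liquid configuration satisfies $b(\xi)\le n^{-5}$, and any configuration below it is liquid. The empty configuration is liquid by Lemma \ref{lm:porous}.

\begin{lemma}[Mixing and stability]\label{lm:liquid}
Let $\xi$ be liquid, with $k:=|\xi|\le m$.
\begin{enumerate}[(i)]
\item At time $T$, the zero-range process started from $\xi$ is within $\cO(n^{-3})$ of $\pi_k$ in total variation.
\item At time $T$, the process with immigration started from $\xi$ is liquid with probability $1-\cO(n^{-3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|\xi'|=k$, we can go from $\xi$ to $\xi'$ by moving at most $m$ particles, one at a time, while staying below $\xi\vee\xi'$. By Lemma \ref{lm:tagged},
\[
\|\mathcal K(\xi,\cdot)-\mathcal K(\xi',\cdot)\|_{\textsc{tv}}\le m\left(b(\xi\vee\xi')+n^{-4}\right).
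\]
Averaging over $\xi'\sim\pi_k$ and using (\ref{eq:ensembles}), we get $\|\mathcal K(\xi,\cdot)-\pi_k\mathcal K\|_{\textsc{tv}}=\cO(n^{-3})$. Without immigration, this is (i).

With immigration, Lemma \ref{lm:domination} gives $\nu_p\mathcal K\preceq\nu_{p_1}$. Let $\mathcal B$ be the set of non-liquid configurations, which is increasing. By (\ref{eq:ensembles}), Markov's inequality and Lemma \ref{lm:porous},
\[
\pi_k\mathcal K(\mathcal B)\le2\nu_p\mathcal K(\mathcal B)\le2\nu_{p_1}(\mathcal B)\le2n^5\nu_q[b]\le2n^{-9}.
\]
This proves (ii).
\end{proof}

\section{Fast mixing from a low potential}\label{sec:fast}

This section proves Proposition \ref{pr:fast}. We begin with the properties of $Z$ used in the rest of the paper.

\subsection{Green function estimates}

The matrix $Z$ is symmetric, vanishes on constants, and inverts $\Delta$ on zero-sum vectors. Thus, for $v\in\dR^n$,
\begin{equation}\label{eq:green}
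(\Delta Zv)_x=v_x-\frac1n\sum_yv_y,\qquad\sum_{x,y}P(x,y)\big((Zv)_y-(Zv)_x\big)^2=2\langle v,Zv\rangle .
\end{equation}

\begin{lemma}[Bounds on $Z$]\label{lm:green}
Set $t_\circ:=2L\trel$.
\begin{enumerate}[(i)]
\item We have $\frac14\le z\le\trel$, $|Z(x,y)|\le z$ and $\sum_yZ(x,y)^2\le z\trel$.
\item If $x\ne y$, then $Z(x,y)\le z-\frac12$.
\item The symmetric matrix $\widetilde Z(x,y):=Z(x,y)+t_\circ/n$ has non-negative entries and row sums $t_\circ$. In particular, $\sum_y|Z(x,y)|\le2t_\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
On zero-sum vectors, the eigenvalues of $Z$ lie in $[\frac12,\trel]$. This gives (i). Testing on $\delta^x-\delta^y$ gives $Z(x,x)+Z(y,y)-2Z(x,y)\ge1$, whence (ii). For (iii), bound the integrand defining $Z$ from below by $-1/n$ for $t\le L\trel$, and by $-e^{-t/\trel}$ afterwards.
\end{proof}

\subsection{Melting the particles}

Fix $\eta\in\Omega$. We split the process as $\eta(t)=\xi(t)+\zeta(t)$, where $\xi$ counts \emph{melted} particles and $\zeta$ counts \emph{unmelted} ones. Initially, $\xi(0)=0$ and $\zeta(0)=\eta$. An arrow from $x$ carries a melted particle if there is one at $x$, and otherwise an unmelted one, if any. A mark at $x$ melts one unmelted particle at $x$, if any. The pair $(\xi,\zeta)$ is Markov, and its sum is the zero-range process.

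The melted particles follow the arrows regardless of $\zeta$, and they are created only at marks. Thus, after any time $s$, the process $\xi$ stays below the process with immigration restarted from $\xi(s)$. Since $|\xi|\le m$ at all times, we can apply Lemma \ref{lm:liquid}(ii) successively at the times $0,T,2T,\ldots$ We conclude that with probability $1-\cO(1/n)$,
\begin{equation}\label{eq:always}
\xi(jT)\text{ is liquid for all integers }j\le n^2,\text{ and all slots in }[0,n^2T]\text{ are porous for }\xi .
\end{equation}

To control $\zeta$, we use the resolvent
\[
G:=(\alpha I+\Delta)^{-1}=\int_0^\infty e^{-\alpha t}e^{-t\Delta}\,dt .
\]
The matrix $\alpha G$ is symmetric and stochastic. Write $a_y:=\one_{(\xi_y=0)}$. If $\zeta_y>0$, then one unmelted particle at $y$ jumps according to $P$ at rate $a_y$, and melts at rate $\alpha$. Take $g=Gv$ with $v\ge0$. Evaluate $g$ at the position of that particle, with the value $0$ once it has melted. The mean rate of change of this value is
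\begin{equation}\label{eq:onestep}
-a_y(\Delta g)_y-\alpha g_y\ \le\ -a_y\big((\Delta+\alpha I)g\big)_y\ =\ -a_yv_y .
\end{equation}

\begin{lemma}[The potential stays low]\label{lm:potential}
There is a deterministic $u=\cO(H(\eta)+LT)$ such that, with probability at least $1-1/n$, we have $(G\zeta(t))_x\le u$ for all $x\in[n]$ and $t\ge0$.
\end{lemma}

\begin{proof}
We have $\eta=\Delta h+\frac mn$, and $h\ge-\frac mnt_\circ$ by Lemma \ref{lm:green}(iii). Hence
\[
u_0:=\max_x(G\eta)_x=\max_x\left(h-\alpha Gh\right)_x+\frac mnT\le H(\eta)+\cO(T).
\]
Set $u:=2u_0+3LT$. By (\ref{eq:onestep}) with $v=\delta^x$, the product $\Pi_x:=\prod_y(1+\alpha G(x,y))^{\zeta_y}$ is a supermartingale. Since $0\le\alpha G(x,y)\le1$, it satisfies
\[
2^{\alpha(G\zeta)_x}\le\Pi_x\le e^{\alpha(G\zeta)_x}.
\]
By the maximal inequality, $(G\zeta)_x$ ever exceeds $u$ with probability at most $e^{\alpha u_0}2^{-\alpha u}\le2^{-3L}\le n^{-2}$. Summing over $x$ completes the proof.
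\end{proof}

\subsection{Proof of fast mixing}

Consider the energy
\[
W:=\langle\zeta,G\zeta\rangle-\sum_yG(y,y)\zeta_y+4T|\zeta| .
\]
Its first two terms together are the sum of $G$ over ordered pairs of distinct unmelted particles. Thus
\begin{equation}\label{eq:W}
4T|\zeta|\le W\le\left(\max_x(G\zeta)_x+4T\right)|\zeta| .
\end{equation}
Apply (\ref{eq:onestep}) with $v=\zeta-\delta^y$ at each $y\in\supp\zeta$. The drift of $W$ is then at most
\[
-2\sum_{y\in\supp\zeta}a_y(\zeta_y-1)-4|\supp\zeta|\ \le\ -2\langle a,\zeta\rangle-2|\supp\zeta| .
\]
Let $R_j$ be the number of jumps of unmelted particles during the $j$th slot. These jumps occur at rate at most $|\supp\zeta|$. Dynkin's formula therefore yields
\[
\EE\left[W(j\tau)+2R_j+2\int_{(j-1)\tau}^{j\tau}\langle a,\zeta\rangle\,dt\ \Big|\ \cF_{(j-1)\tau}\right]\le W((j-1)\tau),
\]
where $(\cF_t)$ is the filtration of the arrows and marks. Throughout the slot, $\zeta_y$ is at least $\zeta_y(j\tau)$ minus the number of unmelted arrivals at $y$ in the slot. If the slot is porous for $\xi$, it follows that
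\[
R_j+\int_{(j-1)\tau}^{j\tau}\langle a,\zeta\rangle\,dt\ \ge\ |\zeta(j\tau)| .
\]
Let $E_j$ be the event that the first $j$ slots are porous for $\xi$ and that $\max_x(G\zeta)_x\le u$ on $[0,j\tau]$. Combining the last two displays with (\ref{eq:W}), we obtain
\[
\left(1+\frac2{u+4T}\right)\EE\left[W(j\tau)\one_{E_j}\right]\le\EE\left[W((j-1)\tau)\one_{E_{j-1}}\right].
\]
Take $j:=\lceil3L(u+4T)\rceil$. Since $W(0)\le T(m^2+4m)$, iteration gives
\[
\PP\left(E_j\cap\{\zeta(j\tau)\ne0\}\right)\le\frac{n^{-3}W(0)}{4T}=\cO(1/n).
\]
Let $J:=\lceil j\tau/T\rceil$. Then $(J+1)T=\cO(L^4H(\eta)+L^{12}\trel)$, and $J\le n^2$ because $H(\eta)\le mz\le mT$. By (\ref{eq:always}) and Lemma \ref{lm:potential}, with probability $1-\cO(1/n)$, all particles have melted by time $JT$ and $\eta(JT)=\xi(JT)$ is liquid. Lemma \ref{lm:liquid}(i) now gives $\dtv(\eta;(J+1)T)=\cO(1/n)$, which is Proposition \ref{pr:fast}.\qed

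\section{Dissolution in an arbitrary geometry}\label{sec:solid}

We first construct the polynomials $V_x$, then show that their maximum decreases at nearly unit speed. This leads to Proposition \ref{pr:dissolution} and Theorem \ref{th:main}. The \emph{martingale of} an observable $f$ means $f(\eta(t))-f(\eta(0))-\int_0^t\cL f(\eta(s))ds$.

\subsection{An exact solution of the Poisson equation}

Let $Q(\eta)$ be the proportion of empty sites, and define
\[
c_n:=\frac{n+m-1}{n-1},\qquad F(\eta):=\frac{\langle\eta,Z\eta\rangle-\sum_yZ(y,y)\eta_y}{2(n-1)},\qquad V_x:=c_nh_x-F .
\]
Since $|h_x|\le mz$ and $0\le\langle\eta,Z\eta\rangle\le mH(\eta)$, we have uniformly on $\Omega$
\begin{equation}\label{eq:compare}
\max_xV_x=\tdis+\cO(z),\qquad0\le H\le\tdis\le\left(1+\frac mn\right)H .
\end{equation}

\begin{lemma}[Main identity]\label{lm:identity}
For every $x\in[n]$,
\[
\cL h_x=\one_{(\eta_x=0)}-Q,\qquad\cL F=1-c_nQ,\qquad\cL V_x=c_n\one_{(\eta_x=0)}-1 .
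\]
\end{lemma}

\begin{proof}
By symmetry of $P$, the drift of the vector $\eta$ is $-\Delta\one_{(\eta>0)}=\Delta\one_{(\eta=0)}$. Multiplying by $Z$ gives the first identity. Next, $2(n-1)F$ is the sum of $Z$ over ordered pairs of distinct particles. A jump from $x$ to $y$ therefore changes $F$ by
\[
\frac{(Z(\eta-\delta^x))_y-(Z(\eta-\delta^x))_x}{n-1}.
\]
Summing against $P(x,y)$ and using (\ref{eq:green}), we find
\[
\cL F=-\frac1{n-1}\sum_{x\colon\eta_x>0}\left(\eta_x-1-\frac{m-1}n\right)=\frac{(n+m-1)(1-Q)-m}{n-1}=1-c_nQ .
\]
The third identity follows from the first two.
\end{proof}

We will also need the size of the increments. For a probability vector $\mu$ on $[n]$, a jump from $x$ to $y$ changes $V_\mu:=\sum_i\mu_iV_i$ by
\begin{equation}\label{eq:increment}
\nabla_{xy}V_\mu:=(Zv)_y-(Zv)_x+\frac{Z(x,y)-Z(x,x)}{n-1},\qquad\text{where }v:=c_n\mu-\frac\eta{n-1}.
\end{equation}
As $\sum_i|v_i|=\cO(1)$, we have $\langle v,Zv\rangle=\cO(z)$. Also, (\ref{eq:green}) applied to each $\delta^x$ shows that
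\begin{equation}\label{eq:diagonal}
\sum_{x,y}P(x,y)\left(\frac{Z(x,y)-Z(x,x)}{n-1}\right)^2\le\frac{2nz}{(n-1)^2}.
\end{equation}
Consequently, uniformly in $\mu$ and $\eta$,
\begin{equation}\label{eq:qv}
\max_{x,y}|\nabla_{xy}V_\mu|=\cO(z),\qquad\sum_{x,y}P(x,y)(\nabla_{xy}V_\mu)^2=\cO(z).
\end{equation}
In particular, the martingale of $V_x$ has variance $\cO(zt)$ at time $t$.

Finally, $V_x$ is rarely large at equilibrium. Under $\pi$, the coordinates are exchangeable, and they have bounded second moments by (\ref{eq:ensembles}). Since the rows of $Z$ sum to zero,
\[
\pi[h_x^2]=\left(\pi[\eta_1^2]-\pi[\eta_1\eta_2]\right)\sum_yZ(x,y)^2=\cO(z\trel).
\]
Together with $F\ge-\cO(z)$ and $z\le\trel$, this yields
\begin{equation}\label{eq:equilibrium}
\pi\left[(V_x)_+^2\right]=\cO(z\trel).
\end{equation}

\subsection{A smoothed maximum principle}\label{sec:smooth}

Since $\Delta h=\eta-\frac mn$, the potential cannot be maximal at an empty site. The largest of the $V_x$ thus always has drift $-1$. This does not bound the drift of $\max_xV_x$, because a jump may change the maximizer. To control that effect, we fix $\kappa\in[1,m]$ and replace $H$ by
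\[
H_\kappa(\eta):=\max_\mu\left\{\langle\mu,h(\eta)\rangle-\frac\kappa2\langle\mu,Z\mu\rangle\right\},
\]
where $\mu$ ranges over probability vectors on $[n]$. Set $U:=c_nH_\kappa-F$. Clearly $H-\kappa z\le H_\kappa\le H$, so
\begin{equation}\label{eq:U}
U=\tdis+\cO(\kappa z).
\end{equation}

\begin{lemma}[Drift of the smoothed maximum]\label{lm:smooth}
Let $\eta\in\Omega$ satisfy $H(\eta)\ge12\kappa z$, and let $A:=\{x\colon h_x(\eta)\ge H(\eta)/2\}$. Then
\[
\cL U(\eta)\le-1+\frac{c_n|A|}\kappa .
\]
If moreover $|A|\le\kappa$, then in the state $\eta$ the predictable quadratic variation of the martingale of $U$ grows at rate $\cO(z)$.
\end{lemma}

\begin{proof}
Let $\mu$ be a maximizer for $\eta$, and set $g:=h-\kappa Z\mu$. By first-order optimality, $\mu$ is carried by the sites where $g$ is maximal. At such a site $x$,
\[
0\le(\Delta g)_x=\eta_x-\kappa\mu_x-\frac{m-\kappa}n .
\]
Hence $\mu$ gives no mass to empty sites. By Lemma \ref{lm:identity}, $\cL V_\mu(\eta)=-1$.

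Now let $\eta'=\eta+\delta^y-\delta^x$ with $\eta_x>0$. Let $h'$ be its potential and $\mu'$ a maximizer for it. Since $\|g-h\|_\infty\le\kappa z$, we have $h\ge H(\eta)-2\kappa z$ on the support of $\mu$. The same holds for $\eta'$, and $\|h'-h\|_\infty\le2z$. Thus $h\ge H(\eta)-6\kappa z$ on both supports. It follows that $\chi:=\mu'-\mu$ lies in the space of zero-sum vectors supported on $A$. Let $(e_j)$ be a basis of this space, orthonormal for the inner product $\langle\cdot,Z\cdot\rangle$. It has fewer than $|A|$ elements and does not depend on $x,y$.

Consider the remainder
\[
R_{xy}:=H_\kappa(\eta')-H_\kappa(\eta)-\langle\mu,h'-h\rangle .
\]
It is non-negative, because $\mu$ is a competitor for $\eta'$, and it is at most $2\|h'-h\|_\infty\le4z$. Expanding the quadratic form and using $\langle\chi,g\rangle\le0$, we get
\[
R_{xy}=\langle\chi,g\rangle+\langle\chi,Z(\delta^y-\delta^x)\rangle-\frac\kappa2\langle\chi,Z\chi\rangle\ \le\ \frac1{2\kappa}\sum_j\big((Ze_j)_y-(Ze_j)_x\big)^2 .
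\]
By (\ref{eq:green}), this implies
\[
\sum_{x,y}\one_{(\eta_x>0)}P(x,y)R_{xy}\le\frac{|A|}\kappa .
\]
Since $U(\eta')-U(\eta)=\nabla_{xy}V_\mu+c_nR_{xy}$, the first claim follows. The second follows from (\ref{eq:qv}) and $R_{xy}^2\le4zR_{xy}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dissolution}]
The assumption on $k$ gives $L^4\trel\le\ell\le zk/L^2$. In particular, $\kappa:=\ell/(12z)$ lies in $[1,m]$, and $t_1:=\tdis(\eta)+L\ell=\cO(zk)$.

Consider a state $\omega$ with $H(\omega)>\ell$ and $\fs(\omega)\le k$. By Lemma \ref{lm:green}(iii),
\[
h(\omega)\le\widetilde Z\omega\le L^2t_\circ+\widetilde Z(\omega-L^2)_+ .
\]
The first term on the right is at most $\ell/4$. The second is a non-negative vector with sum at most $t_\circ k$. The set $A$ of Lemma \ref{lm:smooth} thus satisfies
\[
\frac{|A|}\kappa\le\frac{4t_\circ k}{\kappa H(\omega)}=\frac{96\,\ell}{LH(\omega)}\le\frac{96}L ,
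\]
and we conclude that
\begin{equation}\label{eq:drift}
\cL U(\omega)\ \le\ -1+\frac{96\,c_n\ell}{LH(\omega)}\ \le\ -\frac12 .
\end{equation}

Let $\sigma$ be the minimum of $t_1$ and the first time at which $H\le\ell$ or $\fs>k$. It suffices to show that $\sigma<t_1$ with high probability. Let $M$ be the martingale of $U$. By Lemma \ref{lm:smooth},
\[
\EE[M(\sigma)^2]=\cO(zt_1)=\cO(z^2k)=\cO(\ell^2/L^2).
\]
By Doob's inequality, $\sup_{t\le\sigma}|M(t)|\le\ell$ with probability $1-\cO(L^{-2})$. We work on this event.

By (\ref{eq:compare}) and (\ref{eq:U}), we have $-\cO(\ell)\le U\le\cO(H+\ell)$. The second bound in (\ref{eq:drift}) then shows that for all $t<\sigma$,
\[
\sigma-t\le2\big(U(\eta(t))-U(\eta(\sigma))\big)+4\ell\le C'H(\eta(t)),
\]
for some constant $C'$. Since $t_1/\ell=\cO(n)$, it follows that
\[
\int_0^\sigma\frac{\ell\,dt}{H(\eta(t))}\le\int_0^{t_1}\left(1\wedge\frac{C'\ell}s\right)ds=\cO(L\ell).
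\]
Integrating the first bound in (\ref{eq:drift}), we finally obtain
\[
\sigma\le U(\eta)-U(\eta(\sigma))+\cO(\ell)\le\tdis(\eta)+\cO(\ell)<t_1 .\qedhere
\]
\end{proof}

\subsection{Putting things together: mixing times and cutoff}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:main}]
Apply Proposition \ref{pr:dissolution} with $k=m$, for which the conditions $H\le zk$ and $\fs\le k$ hold on all of $\Omega$. Here $\ell=\cO(L\sqrt{\trel\thit})$. By (\ref{eq:reduction}), uniformly in $\eta$,
\[
\tmix(\eta;\varepsilon)\le\tdis(\eta)+\cO\left(L^5\sqrt{\trel\thit}+L^{12}\trel\right).
\]
By assumption, $L^{12}\trel\le L^6\sqrt{\trel\thit}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:main}]
Let $s:=L\sqrt{\trel\thit}$ and $t:=\tdis(\eta)-s$, which we may assume to be positive. Let $x$ maximize $h(\eta)$, and let $M$ be the martingale of $V_x$. Since $\cL V_x\ge-1$, we have
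\[
V_x(\eta(t))\ge s-\cO(z)+M(t).
\]
Here $z=o(s)$ and $\EE[M(t)^2]=\cO(z\thit)=o(s^2)$. The event $\{V_x\ge s/2\}$ thus has probability $1-o(1)$ at time $t$. By (\ref{eq:equilibrium}), it has probability $o(1)$ under $\pi$. Both estimates are uniform in $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:cutoff}]
Let $x$ maximize $h(\eta)$. Completing the square in (\ref{def:tdis}) gives
\[
\tdis(\eta)=h_x+\frac{m^2}{2n}Z(x,x)-\frac1{2n}\left\langle\eta-m\delta^x,Z(\eta-m\delta^x)\right\rangle .
\]
By Lemma \ref{lm:green}(ii), $h_x\le\eta_xZ(x,x)+(m-\eta_x)(z-\frac12)$. Therefore
\begin{equation}\label{eq:deficit}
\tdis(\eta)\le t_\star-\frac{m-\eta_x}2-\eta_x\left(z-Z(x,x)\right).
\end{equation}
Conversely, $\tdis(m\delta^x)=t_\star$ whenever $Z(x,x)=z$. Thus $\max_\Omega\tdis=t_\star$, and Theorem \ref{th:main} gives the result.
\end{proof}

\section{Fluctuations of the condensate}\label{sec:profile}

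Until the proof of Theorem \ref{th:profile}, we work under the assumptions of Proposition \ref{pr:single}. In particular, $z=\Theta(1)$ and $t_\star=\Theta(n)$. We set
\[
f:=Z\delta^1,\qquad k_1:=k+L\sqrt n=o(n).
\]
By Lemma \ref{lm:green} and the assumption $f_1=z-o(1)$,
\begin{equation}\label{eq:gap}
\frac13\le f_1-f_x\le2z\qquad(x\ne1).
\end{equation}

\subsection{Fluid limit}

\begin{lemma}[No second condensate]\label{lm:bulk}
With probability $1-o(1)$, for all $0\le t\le t'\le3t_\star$,
\[
\sum_{x\ne1}(\eta_x(t)-L^2)_+\le k\qquad\text{and}\qquad\eta_1(t')\le\eta_1(t)+L\sqrt n .
\]
\end{lemma}

\begin{proof}
The second bound follows from (\ref{eq:reflection}) and Doob's inequality for $S_1$.

For the first, let $\omega(\cdot)$ be the process of Lemma \ref{lm:domination} on $\Lambda=[n]\setminus\{1\}$ with $\beta_x=P(1,x)$, started empty. We build it from the same arrows, each arrow out of site $1$ creating a particle. On $\Lambda$, it dominates the zero-range process started from $\eta_1\delta^1$, and $\eta(\cdot)$ exceeds the latter by exactly $k$ particles. It is thus enough to show that $\omega\le L^2$ up to time $3t_\star$.

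Take $\gamma:=\frac1{zn}$ and $\psi_x:=\frac{f_1-f_x}{3z}$, which lies in $[\frac1{9z},\frac23]$ for $x\in\Lambda$. The formula $\phi=1-e^{-\gamma t}\psi$ extends to site $1$ with $\phi_1=1$. So by (\ref{eq:green}), for $x\in\Lambda$,
\[
\beta_x+\sum_{y\in\Lambda}P(x,y)\phi_y-\phi_x=-(\Delta\phi)_x=\frac{e^{-\gamma t}}{3zn}\le\gamma .
\]
Lemma \ref{lm:domination} applies. Since $\gamma t_\star=\cO(1)$, it gives $\PP(\omega_x(t)\ge j)\le e^{-cj}$ for all $j$ and all $t\le3t_\star$, with a constant $c>0$. By a union bound, with high probability all heights are at most $L^2/2$ at all integer times in $[0,3t_\star]$. Likewise, with high probability no site receives more than $L^2/2$ arrows in the unit interval following any of these times.
\end{proof}

All estimates below are made on the event of Lemma \ref{lm:bulk}. Write $\widehat\eta:=\eta-\eta_1\delta^1$ for the configuration with site $1$ emptied. Since $L^2t_\circ\le\sqrt n$, Lemma \ref{lm:green} provides a constant $C_1\ge1$ such that for all $t\le3t_\star$,
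\begin{equation}\label{eq:shape}
\|h(\eta(t))-\eta_1(t)f\|_\infty=\|Z\widehat\eta(t)\|_\infty\le C_1k_1,\qquad\text{and hence}\qquad\langle\widehat\eta(t),Z\widehat\eta(t)\rangle=o(n^2).
\end{equation}
We follow the condensate until the stopping time
\[
\sigma:=\inf\{t\ge0\colon\eta_1(t)\le7C_1k_1\}\wedge2t_\star .
\]
On $[0,\sigma]$ we have $\eta_1\ge6C_1k_1$. By (\ref{eq:gap}) and (\ref{eq:shape}), the potential is then maximal at site $1$, so that $\tdis=V_1+\cO(1)$. From now on, $M$ is the martingale of $V_1$. By Lemma \ref{lm:identity},
\begin{equation}\label{eq:countdown}
t+\tdis(\eta(t))=\tdis(\eta)+M(t)+\cO(1)\qquad(0\le t\le\sigma).
\end{equation}
Let $r(t):=(m-\eta_1(t))/n$ be the density outside site $1$. Inserting (\ref{eq:shape}) into (\ref{def:tdis}) gives
\[
\tdis(\eta(t))=t_\star-zn\left(r(t)+\tfrac12r(t)^2\right)+o(n)\qquad(0\le t\le\sigma).
\]
In particular, $\tdis(\eta)=t_\star+o(n)$. By (\ref{eq:qv}) and Doob's inequality, $\sup_{t\le\sigma}|M(t)|=o_\PP(n)$. Solving (\ref{eq:countdown}) for $r$, we find that uniformly on $[0,\sigma]$,
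\begin{equation}\label{eq:fluid}
r(t)=\bar r(t)+o_\PP(1),\qquad\text{where}\qquad\bar r(t):=\sqrt{1+\frac{2t}{zn}}-1 .
\end{equation}
Since $r\le m/n=\bar r(t_\star)$, this forces $\sigma<2t_\star$ with high probability. Then $r(\sigma)=\rho+o(1)$, and so
\begin{equation}\label{eq:sigma}
\sigma=t_\star+o_\PP(n).
\end{equation}

\subsection{Central limit theorem}

We use the martingale central limit theorem in the following form \cite[Theorem 7.1.4]{EK}. Let $M_n$ be square-integrable martingales started from $0$, whose jumps are bounded by a deterministic $o(1)$ and whose predictable quadratic variations $\langle M_n\rangle$ are continuous. Suppose that $\langle M_n\rangle_\theta\to c(\theta)$ in probability for every $\theta\ge0$, where $c$ is deterministic and continuous. Then $M_n(\theta)$ converges in law to a centered normal variable with variance $c(\theta)$.

\begin{lemma}[Gaussian fluctuations]\label{lm:clt}
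The ratio $M(\sigma)/\fw$ converges in law to a standard normal variable.
\end{lemma}

\begin{proof}
Let $\Gamma_x:=\sum_yP(x,y)(f_y-f_x)^2$. By (\ref{eq:green}) and the symmetry of $P$,
\[
\sum_x\Gamma_x=2f_1,\qquad\sum_xf_x\Gamma_x=\frac12\sum_{x,y}P(x,y)(f_x^2-f_y^2)(f_x-f_y)=\langle f^2,\Delta f\rangle=f_1^2-\frac{\|f\|^2}n .
\]
Since $\|f\|^2\le z\trel=o(n)$, we deduce that
\begin{equation}\label{eq:gamma}
\sum_x\Gamma_x=2z+o(1),\qquad\sum_x\Gamma_x(f_1-f_x)=z^2+o(1).
\end{equation}
For $\mu=\delta^1$, the vector $v$ in (\ref{eq:increment}) equals $(1+r+o(1))\delta^1-\widehat\eta/(n-1)$. By (\ref{eq:green}), (\ref{eq:diagonal}) and (\ref{eq:shape}),
\[
\sum_{x,y}P(x,y)\big(\nabla_{xy}V_1-(1+r)(f_y-f_x)\big)^2=o(1).
\]
Using (\ref{eq:fluid}), we obtain, uniformly for $t\le\sigma$,
\begin{equation}\label{eq:bracket}
\langle M\rangle_t=\int_0^t(1+\bar r(s))^2\,dB(s)+o_\PP(n),\qquad\text{where}\qquad B(t):=\int_0^t\sum_x\Gamma_x\one_{(\eta_x(s)>0)}\,ds .
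\end{equation}

To evaluate $B$, consider the linear observable $Y:=\sum_x\Gamma_x(h_x-h_1)$. While site $1$ is occupied, Lemma \ref{lm:identity} gives $\cL Y=\sum_x\Gamma_x\one_{(\eta_x=0)}$. We can write $Y=\langle Zv',\eta\rangle$ for a fixed vector $v'$ with $\sum_x|v'_x|=\cO(1)$. By (\ref{eq:green}), the martingale of $Y$ thus has variance $\cO(t)$, so it is uniformly $o_\PP(n)$ on $[0,\sigma]$. Moreover, (\ref{eq:shape}) and (\ref{eq:gamma}) give
\[
Y(\eta(t))-Y(\eta)=z^2n\,r(t)+o(n).
\]
Hence, uniformly for $t\le\sigma$,
\[
B(t)=2zt-z^2n\,r(t)+o_\PP(n)=z^2n\left(\bar r(t)+\bar r(t)^2\right)+o_\PP(n).
\]
The integrand in (\ref{eq:bracket}) is deterministic, monotone and bounded. Integration by parts therefore allows us to substitute this estimate, and we find
\[
\langle M\rangle_t=z^2n\int_0^{\bar r(t)}(1+r)^2(1+2r)\,dr+o_\PP(n)=z^2n\,\fv(\bar r(t))+o_\PP(n).
\]
Now let $M_n(\theta):=M((zn\theta)\wedge\sigma)/(z\sqrt n)$. Its jumps are $\cO(n^{-1/2})$ by (\ref{eq:qv}). By (\ref{eq:sigma}), $\langle M_n\rangle_\theta$ tends in probability to $\fv\big((\sqrt{1+2\theta}-1)\wedge\rho\big)$. Choosing $\theta>2\rho+\rho^2$, so that $zn\theta\ge\sigma$, completes the proof.
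\end{proof}

\subsection{Putting things together: the profile}

\begin{proof}[Proof of the lower bound in Proposition \ref{pr:single}]
Let $t:=\tdis(\eta)+\lambda\fw=t_\star+o(n)$. By (\ref{eq:qv}), (\ref{eq:sigma}) and bounded convergence,
\[
\EE\left[(M(t)-M(\sigma))^2\right]=\cO\left(\EE|t-\sigma|\right)=o(n).
\]
Since $\cL V_1\ge-1$, it follows that
\[
V_1(\eta(t))\ge M(\sigma)-\lambda\fw-o_\PP(\sqrt n).
\]
Fix $\varepsilon>0$. By Lemma \ref{lm:clt}, the event $\{V_1\ge\varepsilon\fw\}$ has probability at least $1-\Phi(\lambda+\varepsilon)-o(1)$ at time $t$. By (\ref{eq:equilibrium}), it has probability $o(1)$ under $\pi$. We conclude by letting $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition \ref{pr:single}]
Let $k_2:=C_2k_1$ with $C_2$ a large constant. By Lemma \ref{lm:bulk}, (\ref{eq:shape}) and (\ref{eq:sigma}), with high probability
\[
H(\eta(\sigma))\le zk_2\qquad\text{and}\qquad\fs(\eta(t))\le k_2\quad\text{for all }t\in[\sigma,3t_\star].
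\]
Also, $L^6\trel/z\le k_2\le m$. We may thus apply Proposition \ref{pr:dissolution} at the stopping time $\sigma$, with $k_2$ in place of $k$ and $\ell:=L\sqrt{zk_2\trel}$. The time horizon in that proposition is $\cO(k_2)=o(n)$, so it ends before $3t_\star$. With high probability, we therefore have $H\le\ell$ at some time not exceeding
\[
\sigma+\tdis(\eta(\sigma))+L\ell=\tdis(\eta)+M(\sigma)+L\ell+\cO(1),
\]
where we have used (\ref{eq:countdown}). With $C$ as in (\ref{eq:reduction}), assumption (\ref{assume:profile}) and the inequality of arithmetic and geometric means give
\[
L\ell+C(L^4\ell+L^{12}\trel)=\cO\left(\sqrt{kL^{10}\trel}+\sqrt{n^{1/2}L^{11}\trel}+L^{12}\trel\right)\le\frac k2+o(\sqrt n).
\]
Hence, by (\ref{eq:reduction}),
\[
\dtv\left(\eta;\,\tdis(\eta)+\tfrac k2+\lambda\fw\right)\le\PP\left(M(\sigma)>\lambda\fw-o(\sqrt n)\right)+o(1).
\]
The right-hand side tends to $1-\Phi(\lambda)$ by Lemma \ref{lm:clt}.
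\end{proof}

\begin{proof}[Proof of Theorem \ref{th:profile}]
For the lower bound, label the sites so that $Z(1,1)=z$ and apply Proposition \ref{pr:single} to $\eta=m\delta^1$, for which $\tdis(\eta)=t_\star$.

For the upper bound, let $\eta$ attain the maximum defining $\dtv(t_\star+\lambda\fw)$, and label the sites so that $h(\eta)$ is maximal at site $1$. We distinguish two cases, passing to subsequences if necessary.

Suppose first that $\tdis(\eta)\le t_\star-n^{4/5}$. Under (\ref{assume:profile}), Theorem \ref{th:main} applies with an error term $o(n^{3/4})$. Hence $\dtv(\eta;t_\star+\lambda\fw)\to0$.

Suppose now that $\tdis(\eta)>t_\star-n^{4/5}$, and set $k:=m-\eta_1$. Then (\ref{eq:deficit}) shows that
\[
k\le2n^{4/5},\qquad Z(1,1)=z-o(1),\qquad\tdis(\eta)+\frac k2\le t_\star .
\]
Proposition \ref{pr:single} applies and gives $\limsup\dtv(\eta;t_\star+\lambda\fw)\le1-\Phi(\lambda)$, as required.
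\end{proof}

\end{document}
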